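# The isoperimetric problem in $\widetilde{\mathrm{SL}}_2(\mathbb R)$ and in all Berger spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the isoperimetric regions of every volume in the homogeneous spaces $\mathbb E(\kappa,\tau)$, $\tau\ne0$. In $\widetilde{\mathrm{SL}}_2(\mathbb R)$ they are bounded by the rotational spheres of constant mean curvature. The same holds in the Berger spheres above an explicit fibre length. Below that length there is a single transition from spheres to Hopf tori before half the total volume.

## 1. Introduction

Let $M=\mathbb E(\kappa,\tau)$ be the simply connected homogeneous 3-manifold that fibres, with bundle curvature $\tau$, over the surface of constant curvature $\kappa$. We assume $\tau>0$ and $\kappa\ne4\tau^2$. Then $M$ is $\widetilde{\mathrm{SL}}_2(\mathbb R)$ if $\kappa<0$, the Heisenberg space $\mathrm{Nil}_3$ if $\kappa=0$, and a Berger sphere if $\kappa>0$.

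In the last case we scale to $\kappa=4$ and write $M=\mathbb S^3_\tau$. This is the unit sphere of $\mathbb C^2$ with the length of the Hopf fibres multiplied by $\tau$. Its volume is $\mathcal V=2\pi^2\tau$. A *solid Hopf torus* is a region congruent to $\{|z_1|\le \text{const}\}$.

An *isoperimetric region* minimizes boundary area among regions of the same volume $V$. The minimum is denoted $I(V)$.

**Previous results.** Abresch and Rosenberg [AR] proved that constant mean curvature (CMC) spheres in $M$ are rotational. Torralbo [T] described them explicitly. He observed numerically that Hopf tori enclose some volumes more efficiently when $\tau$ is below about $0.41$. Alexandrov reflection is not available in these spaces, and the problem is to control competitors of positive genus. The following was known.

- Torralbo and Urbano [TU] solved the isoperimetric problem in $\mathbb S^3_\tau$ for $1/3\le\tau^2<1$.
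- Chen and Gaspar [CG] bounded $I$ below by the profile of $\mathbb S^2\times\mathbb S^1$. They deduced that the Clifford torus realizes the min-max width of $\mathbb S^3_\tau$ for $\tau<1/\pi$.
- Espinar and Mira [EM] recently solved the problem in $\mathrm{Nil}_3$, using the Heisenberg dilations.

In the Thurston geometries other than $\widetilde{\mathrm{SL}}_2(\mathbb R)$, isoperimetric boundaries are known to consist of CMC spheres. This is classical for the space forms; see [HH, Pe] for the products, [DM] for $\mathrm{Sol}_3$, and [EM]. We settle this last geometry and all the Berger spheres.

**Theorem A.** *Let $\kappa<4\tau^2$. For each volume, $\mathbb E(\kappa,\tau)$ has exactly one isoperimetric region up to isometry, and its boundary is a rotational CMC sphere. Every CMC sphere occurs.*

This covers $\widetilde{\mathrm{SL}}_2(\mathbb R)$ for all $\kappa<0$, and $\mathbb S^3_\tau$ for all $\tau>1$. The case $\kappa=0$ is the result of [EM].

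Let $\tau_*\approx0.408$ be the unique solution in $(0,1)$ of
$$1+\frac{\tau^2}{\sqrt{1-\tau^2}}\operatorname{artanh}\sqrt{1-\tau^2}=\pi\tau .$$
At this value the great sphere and the Clifford torus have equal area.

**Theorem B.** *Let $0<\tau<1$. The isoperimetric regions of $\mathbb S^3_\tau$ of volume $V\le\mathcal V/2$ are as follows.*

1. *If $\tau>\tau_*$, they are balls bounded by rotational CMC spheres.*
2. *If $\tau\le\tau_*$, there is $V_*\in(0,\mathcal V/2]$ such that they are such balls for $V<V_*$ and solid Hopf tori for $V>V_*$. Exactly these two types occur at $V_*$. Moreover, $V_*=\mathcal V/2$ if and only if $\tau=\tau_*$.*

*For a given volume, the region of each type is unique up to isometry.*

Larger volumes follow by taking complements. The number $V_*$ is the unique zero of an explicit function, given in §5.3.

**Corollary C.** *The Almgren–Pitts width of $\mathbb S^3_\tau$ is the area of the Clifford torus if $\tau\le\tau_*$, and the area of the great sphere if $\tau\ge\tau_*$.*

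**Method.** For Theorem A, we show that positive genus forces the profile to satisfy a differential inequality whose reverse holds for the spheres.

The main step in Theorem B concerns tori. We represent CMC surfaces of $\mathbb S^3_\tau$ by Euclidean CMC surfaces together with a parallel section of a flat connection. Bäcklund transformations then deform an isoperimetric torus through isoperimetric tori. A certain integral changes sign along this deformation, and where it vanishes the second variation forces a Hopf torus.

Both arguments use minimality, so we do not classify all stable CMC surfaces.

## 2. Preliminaries

Put $\epsilon=\kappa-4\tau^2$. For a surface of constant mean curvature $H$, put
$$\delta=4H^2+\kappa,\qquad \gamma=\sqrt{|\epsilon|/\delta}\quad(\text{if }\delta>0).$$

### Surfaces

Let $\Sigma$ be a closed oriented CMC surface of genus $g$ and area $A$. Let $N$ be its unit normal, chosen inward when $\Sigma$ bounds a region. Let $B$ be the shape operator and $J=N\times\cdot$. Decompose the unit vertical Killing field as $\xi=T+\nu N$. By [D],
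$$\nabla\nu=-BT-\tau JT,\quad \operatorname{div}T=2H\nu,\quad \operatorname{div}JT=2\tau\nu,\quad K=\det B+\tau^2+\epsilon\nu^2. \tag{1}$$
The Jacobi operator is $L=\Delta+q$, where
$$q=|B|^2+\operatorname{Ric}(N)=\delta+\epsilon\nu^2-2K,\qquad \int_\Sigma q=\delta A+\epsilon\int_\Sigma\nu^2+8\pi(g-1). \tag{2}$$
We write $Q(f_1,f_2)=-\int f_1Lf_2$ and $Q(f)=Q(f,f)$. Normal components of Killing fields solve $Lu=0$.

### Isoperimetric regions

We use the following standard facts; see [R], and [BP, MJ] for the last two.

- Isoperimetric regions exist for every volume and are compact. Their boundaries are smooth and CMC, and $Q(f)\ge0$ whenever $\int f=0$. The profile $I$ is continuous, with $I(0^+)=0$.
- If $M$ is compact, isoperimetric regions whose volumes converge in $(0,\mathcal V)$ subconverge smoothly to an isoperimetric region.
- If $M$ is compact, isoperimetric regions of small volume are bounded by spheres.
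- If $\operatorname{Ric}>0$, as in $\mathbb S^3_\tau$ for $\tau<1$, then $I$ is concave.

On each boundary component, some Killing field has a nonzero normal component. This function has mean zero by the divergence theorem, so it changes sign. Hence $Q$ has a negative direction on each component. It follows that an isoperimetric boundary is connected and that $Q$ has index one.

Deform an isoperimetric region of volume $V$ with normal speed $f>0$, and let $a(v)$ be the area as a function of the volume. Near $V$,
$$a\ge I,\qquad a(V)=I(V),\qquad a'(V)=2H,\qquad a''(V)=\frac{Q(f)}{(\int f)^2}. \tag{3}$$
The use of such upper barriers goes back to Bavard and Pansu [BP].

### Spheres

By [AR, T], the CMC spheres of $M$ are, up to congruence, the rotational spheres $S_H$, one for each $H\ge0$ with $\delta>0$. Their areas are [T, Proposition 2]
$$A_H=\frac{8\pi}{\delta}\cdot\begin{cases}1+(\gamma^{-1}+\gamma)\arctan\gamma,&\epsilon<0,\\ 1+(\gamma^{-1}-\gamma)\operatorname{artanh}\gamma,&\epsilon>0.\end{cases} \tag{4}$$
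Each $S_H$ bounds an immersed ball $\Omega_H$ on its mean convex side. This ball is embedded whenever $S_H$ is, which is always the case if $\epsilon<0$. Its volume $V_H$, counted with multiplicity, satisfies $dA_H=2H\,dV_H$ and tends to $0$ as $H\to\infty$. In a Berger sphere, $S_0$ is a great sphere and $V_0=\mathcal V/2$.

## 3. Proof of Theorem A

In this section $\epsilon<0$. The test function below was used on spheres in [TU], and on surfaces of positive genus in $\mathrm{Nil}_3$ in [EM]. Formula (5) extends an integral formula of [EM].

**Proposition 1.** *Let $\Sigma$ be a closed CMC surface with $g\ge1$ and $\delta>0$. Put $u=\gamma\nu$, $\alpha=\arctan u$ and $f=1+u\alpha$. Then*
$$A\,Q(f)<-\frac\delta2\Big(\int f\Big)^2 .$$

*Proof.* Let $U=2HT+2\tau JT$ and $D=\det B+\tau^2$. From (1),
$$\operatorname{div}U=(\delta-\epsilon)\nu,\qquad |U|^2=(\delta-\epsilon)(1-\nu^2),\qquad \langle\nabla\nu+U,\nabla\nu\rangle=-(1-\nu^2)D.$$
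If $\psi(\pm1)=0$, these identities and $\Delta\nu=-q\nu$ give
$$\operatorname{div}\Big(\frac{\psi(\nu)}{1-\nu^2}(\nabla\nu+U)\Big)=-\psi'(\nu)D-\epsilon\nu\psi(\nu).$$
Together with Gauss–Bonnet, this shows that for every smooth odd $\psi$,
$$\int\big(\psi'(\nu)D+\epsilon\nu\psi(\nu)\big)=4\pi(1-g)\psi(1). \tag{5}$$

Let $\rho$ be even. Multiply $|\nabla\nu|^2=-(1-\nu^2)D-\langle U,\nabla\nu\rangle$ by $\rho(\nu)$ and integrate. Apply (5) with $\psi'=(1-t^2)\rho$ to the first term, and integrate the second by parts. This gives
$$\int_\Sigma\rho(\nu)|\nabla\nu|^2=\int_\Sigma\nu\int_0^\nu(\delta-\epsilon t^2)\rho\,dt+4\pi(g-1)\int_0^1(1-t^2)\rho\,dt .$$
Now $\delta-\epsilon t^2=\delta(1+\gamma^2t^2)$. Taking $\rho=\gamma^2/(1+\gamma^2t^2)$, and using (2), we obtain
$$\int(1+u^2)|\nabla\alpha|^2\ge\delta\int u^2,\qquad \int q\ge\delta\int(1-u^2).$$

Since $Lu=0$, we have $Q(u\alpha)=\int u^2|\nabla\alpha|^2$ and $Q(1,u\alpha)=-\int(1+u^2)|\nabla\alpha|^2$. Therefore
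$$-Q(f)=\int q+\int(2+u^2)|\nabla\alpha|^2\ \ge\ \delta A+\int|\nabla\alpha|^2 .$$

Finally, let $E=\int u\alpha$. Then $(\delta-\epsilon)E=-\gamma\int\langle\nabla\alpha,U\rangle$. By Cauchy–Schwarz, $A\int|\nabla\alpha|^2\ge\delta(1+\gamma^{-2})E^2$. Thus
$$-A\,Q(f)\ge\delta\big(A^2+(1+\gamma^{-2})E^2\big)>\tfrac\delta2(A+E)^2.\qquad\square$$

So an isoperimetric boundary of positive genus with $\delta>0$ has a barrier (3) satisfying
$$a\,a''<-\delta/2\quad\text{at }V. \tag{6}$$

By (4), $\delta A_H$ is strictly increasing in $\gamma$, hence strictly decreasing in $\delta$. Consequently the balls $\Omega_H$, together with their complements if $\kappa>0$, realize each volume exactly once up to congruence. Let $I_S\ge I$ be their area as a function of volume. It is smooth, with $I_S'=2H$ and $I_S''=(2\,dA_H/d\delta)^{-1}$. Since $dA_H/d\delta<-A_H/\delta$,
$$I_SI_S''>-\delta/2. \tag{7}$$
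It remains to show that every isoperimetric boundary is a sphere.

### The case $\kappa>0$

The function $I^{3/2}-I_S^{3/2}$ is nonpositive and vanishes at $0$ and $\mathcal V$. Let $V$ be any interior point where it attains its minimum. If an isoperimetric boundary of volume $V$ had positive genus, (6) and (7) would give, at $V$,
$$(a^{3/2})''<-\tfrac34\kappa\,I^{-1/2}\le-\tfrac34\kappa\,I_S^{-1/2}<(I_S^{3/2})''.$$
This is impossible, because $a^{3/2}-I_S^{3/2}$ has a local minimum at $V$.

So all isoperimetric boundaries at a minimum point are spheres. The minimum is therefore zero, and every volume is a minimum point.

### The case $\kappa\le0$

We first need a crude lower bound for large $V$. If $\kappa=0$, Pansu's inequality [Pa] gives $I(V)\ge c_0V^{3/4}$ for some $c_0>0$.

If $\kappa<0$, consider a compact smooth region of volume $V$ and boundary area $A$. Let $\ell(x)$ be the length of its intersection with the fibre over $x$, and let $b$ be the area of $\{\ell>0\}$. The fibres are lines, so $\int|\nu|\ge2b$. The divergence theorem for horizontal lifts shows that $\int|T|$ is at least the total variation of $\ell$. By the coarea formula and the hyperbolic isoperimetric inequality, that variation is at least $V\sqrt{-\kappa+4\pi/b}$. Hence
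$$A^2\ge\Big(\int|\nu|\Big)^2+\Big(\int|T|\Big)^2\ge4b^2-\kappa V^2+\frac{4\pi V^2}{b}\ge-\kappa V^2+c_0V^{4/3}.$$

Now fix a volume $\bar V$. Let $m$ be the value of $\delta A_H$ for the sphere enclosing $\bar V$, and define
$$\Psi(A)=\int_0^A\Big(\frac mx-\kappa\Big)^{-1/2}dx,\qquad \mathcal F(V)=\Psi(I(V))-V,\qquad \mathcal F_S(V)=\Psi(I_S(V))-V.$$
The derivative $\mathcal F_S'$ has the sign of $\delta A_H-m$. So $\mathcal F_S$ has a unique minimum, at $\bar V$, and its value there is negative.

If $\kappa=0$, then $\Psi$ is a multiple of $A^{3/2}$. If $\kappa<0$, then $\Psi(A)=A/\sqrt{-\kappa}+O(\log A)$. In both cases the lower bounds above give $\mathcal F\to+\infty$ as $V\to\infty$. Since $\mathcal F\le\mathcal F_S$ and $\mathcal F(0^+)=0$, the function $\mathcal F$ attains its minimum at some $V>0$.

Take any isoperimetric boundary of this volume. For each barrier $a$, the function $\Psi(a(v))-v$ has a local minimum at $V$. The vanishing of its first derivative gives $\delta=m/A>0$. Its second derivative is then
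$$\Psi'(A)\Big(a''+\frac{\delta}{2A}\Big)\ge0 .$$
By (6), the boundary is a sphere. Thus
$$\mathcal F_S(V)=\mathcal F(V)\le\mathcal F(\bar V)\le\mathcal F_S(\bar V),$$
which forces $V=\bar V$. As $\bar V$ was arbitrary, Theorem A follows. $\square$

## 4. Isoperimetric tori

From now on $M=\mathbb S^3_\tau$ with $0<\tau<1$. Put $c=1-\tau^2$, so that $\epsilon=4c$ and $\gamma^2=c/(1+H^2)$. Note that $q>0$.

**Theorem 2.** *An isoperimetric region of $\mathbb S^3_\tau$ whose boundary has genus one is a solid Hopf torus.*

### 4.1. Conservation laws

Identify $\mathfrak{su}(2)$ with $\mathbb R^3$ so that the matrix product is $ab=-a\cdot b+a\times b$. Extend $\cdot$ and $\times$ complex bilinearly. On an oriented surface we use the Hodge star $*v^\flat=(Jv)^\flat$. The $(1,0)$ and $(0,1)$ parts of a 1-form are marked by $'$ and $''$, so $*$ acts as $-i$ on the first.

For an immersion $X:\Sigma\to\mathbb S^3\subset\mathbb C^2$, define an $\mathbb R^3$-valued form $\theta$, a unit vector $p$, a real form $\eta$ and an operator $G$ by
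$$dX=\theta X,\qquad pX=iX,\qquad \eta=\theta\cdot p,\qquad Ga=a-c(a\cdot p)p.$$
Then $d\theta=\theta\wedge\theta$ and $dp=2\theta\times p$. The Berger metric and volume form are
$$\langle aX,bX\rangle=Ga\cdot b,\qquad \mathrm{vol}(a_1X,a_2X,a_3X)=\tau\det(a_1,a_2,a_3).$$
Also $\xi=pX/\tau$ and $T^\flat=\tau\eta$.

The fields $K_a(X)=aX$ are Killing. Define $Y:\Sigma\to\mathbb R^3$ by $a\cdot Y=\langle K_a,N\rangle$. Then
$$N=(G^{-1}Y)X,\qquad Y\cdot p=\tau\nu,\qquad |Y|^2+c\nu^2=1.$$
In particular $Y$ never vanishes. If $H_X$ is the mean curvature of $X$, then
$$d\theta=\tfrac2\tau Y\,dA,\qquad d{*G\theta}=2H_XY\,dA,\qquad d\eta=-2\nu\,dA. \tag{8}$$
So $X$ has constant mean curvature $H$ if and only if the flux form
$$F=H\tau\,\theta-*G\theta$$
is closed. Assume this from now on.

Put $Y_4=\sqrt c\,\nu$ and $\mathbf Y=(Y_1,Y_2,Y_3,Y_4)$. Then $|\mathbf Y|=1$ and $L\mathbf Y=0$. Thus $\mathbf Y$ is a harmonic map into the round 3-sphere, with $|d\mathbf Y|^2=q$. The forms
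$$j_{kl}=Y_k*dY_l-Y_l*dY_k$$
are closed.

**Lemma 3.** *The forms $j_{k4}$ and $Y\times*dY+2F$ are exact. If $\Sigma$ is a torus, then $\int Y_3\,dY_1\wedge dY_2=0$.*

*Proof.* Let $K_i=k_i+u_iN$, $i=1,2$, be Killing fields, and put $w_i=-\bar\nabla_NK_i$. For suitable functions $\rho_i$,
$$\nabla_vk_i=u_iBv+\rho_iJv,\qquad \nabla u_i=-Bk_i+w_i,$$
$$[K_1,K_2]^\top=\rho_2Jk_1-\rho_1Jk_2+u_2w_1-u_1w_2.$$
Differentiating $\langle Jk_1,k_2\rangle$ and using $JBJ=B-2H$, we get
$$u_1*du_2-u_2*du_1=-d\langle Jk_1,k_2\rangle-*[K_1,K_2]^\flat-2H\,\mathrm{vol}(K_1,K_2,\cdot).$$

For the pair $(\xi,K_a)$ the bracket vanishes and $\mathrm{vol}(\xi,K_a,\cdot)=\frac12a\cdot dp$. So $j_{k4}$ is exact. For the pair $(K_a,K_b)$ the bracket is $-2K_{a\times b}$, and we obtain
$$Y\times*dY=-2F-\tau\,d(G^{-1}Y).$$
Take the $L^2$ product of this identity with $dY$. Since $Y\cdot G^{-1}Y=1$, the result is
$$6\int Y_3\,dY_1\wedge dY_2=2\int Y\cdot d{*F}-\tau\int q. \tag{9}$$

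We have $dp(T)=-2\nu\,Y\times p$ and $dp(JT)=-2(Y-\tau\nu p)$. Hence
$$d{*(\eta p)}=\tfrac{2\nu}\tau(Hp-Y\times p)\,dA,\qquad d(\eta p)=(\tfrac2\tau Y-4\nu p)\,dA.$$
With (8) and $G\theta=\theta-c\eta p$, these give
$$Y\cdot d{*\theta}=2H\,dA,\qquad Y\cdot d(G\theta)=2\tau(1+c\nu^2)\,dA.$$
So $2Y\cdot d{*F}=\tau(\delta+\epsilon\nu^2)\,dA$. By (2), the right side of (9) equals $2\tau\int K=0$. $\square$

The test functions in the next lemma are modelled on the nonlocal symmetries of sigma models [Do].

**Lemma 4.** *Let $\Sigma$ be a CMC torus on which $Q$ has index one. Suppose that the periods of $F$ are parallel to the third coordinate axis, and that*
$$\beta:=\int Y_4\,dY_1\wedge dY_2=0.$$
*Then $\nu\equiv0$.*

*Proof.* **Step 1: $dY_1\wedge dY_2\equiv0$.** By Lemma 3, we can write $j_{kl}=d\chi_{kl}$, with $\chi_{lk}=-\chi_{kl}$, for every pair except $\{k,l\}=\{1,2\}$. Define $P_{kl}$ by $dY_k\wedge dY_l=P_{kl}\,dA$. Then $\Delta\chi_{kl}=-2P_{kl}$, and
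$$L(Y_i\chi_{kl})=-2\,(Y_iP_{kl}+Y_kP_{il}-Y_lP_{ik}).$$
Set
$$\begin{aligned}\Xi_1&=-Y_3\chi_{23}-Y_4\chi_{24},&\qquad \Xi_3&=Y_1\chi_{23}-Y_2\chi_{13},\\ \Xi_2&=Y_3\chi_{13}+Y_4\chi_{14},& \Xi_4&=Y_1\chi_{24}-Y_2\chi_{14}.\end{aligned}$$
Using $\sum_k Y_k\,dY_k=0$, we find
$$L\Xi_k=4P_{12}Y_k\quad(k=1,\dots,4),\qquad \sum_k\Xi_kY_k=0.$$
Hence $\sum_kQ(\Xi_k)=0$.

Moreover, $Q(\Xi_k,1)=-4\int Y_k\,dY_1\wedge dY_2$ vanishes for every $k$. This follows from Stokes' theorem for $k=1,2$, from Lemma 3 for $k=3$, and from the hypothesis for $k=4$.

Since $Q(1)<0$ and the index is one, $Q$ is nonnegative on the $Q$-orthogonal complement of the constants. Therefore each $Q(\Xi_k)$ vanishes, and then $L\Xi_k=0$. This gives $P_{12}=0$.

**Step 2: flat coordinates.** The form $Y_1dY_2-Y_2dY_1$ is now harmonic.

Suppose it is zero. By analyticity $Y_1$ and $Y_2$ are linearly dependent, so after a rotation $Y_1=0$. Then $Y_2+iY_3=|Y|e^{i\phi}$ never vanishes, and
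$$\int|Y|^2|d\phi|^2=\int d\phi\wedge d\chi_{23}=0.$$
Thus $|Y|$ is a positive solution of $Lu=0$, which is impossible because $q>0$.

We may therefore write $Y_1dY_2-Y_2dY_1=dx$ in flat conformal coordinates $x+iy$. It follows that the argument, and then the modulus, of $Y_1+iY_2$ depend only on $x$. This function is not constant, so the lines $x=\text{const}$ are closed.

**Step 3: $w=Y_3+iY_4$ vanishes.** Suppose not. Since $|\mathbf Y|=1$, the modulus $|w|$ depends only on $x$. Put $\chi=\chi_{34}$. Where $w\ne0$,
$$d\chi=|w|^2*d\arg w,\qquad\text{so}\qquad d(|w|^{-2}*d\chi)=0.$$
The derivative $\chi_y$ solves the same elliptic equation. It vanishes where $w=0$, and it has mean zero on each circle $x=\text{const}$. By the strong maximum principle, $\chi_y=0$.

On a strip where $w\ne0$, it follows that $d\arg w=l\,dy$ for a constant $l$. By analyticity, $\chi_x=-l|w|^2$ on all of $\Sigma$. Integration gives $l=0$, so $w$ depends only on $x$.

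For $i\in\{1,2\}$ and $k\in\{3,4\}$, the form $j_{ik}$ is now $dy$ times the constant Wronskian of $Y_i$ and $Y_k$. It is exact, so this Wronskian is zero. The Wronskian of $Y_1$ and $Y_2$ is $1$. Hence $w=0$. $\square$

### 4.2. A Euclidean representation

Define the constants
$$r=\sqrt{c(1+H^2)}=c/\gamma,\qquad \mu_0=H\tau+ir,\qquad k=\tau r-iHc.$$
They satisfy
$$(H\tau+i)^2+r^2=(H+i\tau)^2,\qquad k(\mu_0\pm i)=(r\pm c)(H\pm i\tau). \tag{10}$$
In particular $\mu_0\ne\pm i$.

For a map $X$ from a Riemann surface to $\mathbb S^3$, put
$$\omega[X]=H\tau\,\theta-*G\theta+r\,\theta\times p=F+\tfrac r2\,dp. \tag{11}$$
Write $\omega=\omega[X]$, so that $\omega'=(H\tau+iG)\theta'+r\theta'\times p$. By (10),
$$\omega'\cdot\omega'=(H+i\tau)^2\,G\theta'\cdot\theta', \tag{12}$$
$$(H+i\tau)^2\theta'=(H\tau+i)\omega'-r\,\omega'\times p+\tfrac{Hc}{\tau}(\omega'\cdot p)p. \tag{13}$$

Call an $\mathbb R^3$-valued form $\omega$ *admissible* if it is closed and $\omega'$ is isotropic and nowhere zero. Such a form is locally the differential of a conformal immersion into $\mathbb R^3$. By (11)–(13), $X$ is a conformal immersion of mean curvature $H$ if and only if $\omega[X]$ is admissible.

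Associate to $\omega$ the family of connections on $\Sigma\times\mathbb C^2$
$$\nabla^\mu=d-\frac{\omega'}{\mu+i}-\frac{\omega''}{\mu-i},\qquad \mu\ne\pm i.$$
They are unitary for real $\mu$ and trivial at $\mu=\infty$.

**Lemma 5.**

(a) *Let $X$ be a conformal immersion of mean curvature $H$, and let $\omega=\omega[X]$. There is a real function $t$ on the universal cover such that $e^{kt}X$ is $\nabla^{\mu_0}$-parallel. Moreover $d{*\omega}=\omega\wedge\omega$, and every $\nabla^\mu$ is flat.*

(b) *Conversely, let $\omega$ be admissible. Suppose that $e^{kt}X$ is $\nabla^{\mu_0}$-parallel, with $t$ real and $|X|=1$. Then $\omega[X]=\omega$, so $X$ is a conformal immersion of mean curvature $H$.*

(c) *Let $n$ be the Euclidean unit normal of $\omega=\omega[X]$, and put $\jmath=n\times\cdot$. Then*
$$\nu=\frac{n\cdot p+\gamma}{1+\gamma\,n\cdot p},\qquad Y=\tau n+\gamma(\tau-H\jmath)v,\qquad v:=\frac{p-(n\cdot p)n}{1+\gamma\,n\cdot p},$$
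*and $|v|^2=(1-\nu^2)/(1-\gamma^2)$.*

*Proof.* (a) Since $pX=iX$ and $\theta\times p=\theta p+\eta$,
$$\omega'X=(\mu_0+i)\theta'X+(r+c)\eta'X,\qquad \omega''X=(\mu_0-i)\theta''X+(r-c)\eta''X.$$
By (10), this gives the pointwise identity
$$\Big(\frac{\omega'}{\mu_0+i}+\frac{\omega''}{\mu_0-i}\Big)X=(\theta+k\sigma)X,\qquad \sigma=\frac{H\eta+\tau*\eta}{H^2+\tau^2}. \tag{14}$$
The form $\sigma$ is closed, by (8) and $\operatorname{div}T=2H\nu$. Take $t$ with $dt=\sigma$.

The curvature of $\nabla^\mu$ is $(\omega\wedge\omega-d{*\omega})/(\mu^2+1)$. The numerator is $\mathfrak{su}(2)$-valued and annihilates $X$, so it vanishes.

(b) By (13), there is a unique real form $\tilde\theta$ that produces $\omega$ when substituted for $\theta$ in (11). Identity (14) is algebraic, so it holds for $\tilde\theta$ and the corresponding $\tilde\sigma$. Parallelism then reads
$$(\theta+k\,dt)X=(\tilde\theta+k\tilde\sigma)X.$$
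As $\operatorname{Re}k\neq0$, we have $\mathbb C^2=\mathfrak{su}(2)X\oplus\mathbb RkX$. Hence $\theta=\tilde\theta$.

(c) Put $\tilde Y=\tau(n+\gamma p)+H\gamma\,p\times n$. Since $n\times\omega'=i\omega'$,
$$\tilde Y\cdot\omega'=\gamma(\tau+iH)\,\omega'\cdot p,\qquad \tilde Y\cdot(\omega'\times p)=(i\tau+H\gamma\,n\cdot p)\,\omega'\cdot p,$$
and $\tilde Y\cdot p=\tau(n\cdot p+\gamma)$. Substitution in (13) gives $\tilde Y\cdot\theta'=0$, so $\tilde Y$ is parallel to $Y$. Also
$$|\tilde Y|^2+c(n\cdot p+\gamma)^2=(1+\gamma\,n\cdot p)^2.$$
Therefore $Y=\pm\tilde Y/(1+\gamma\,n\cdot p)$.

The sign is constant on the connected set of all possible pairs $(p,\omega')$. It is $+$ when $p=n$, because $\theta'$ is then a complex multiple of $\omega'$. The stated formulas follow. $\square$

The equation $d{*\omega}=\omega\wedge\omega$ says that the Euclidean surface has mean curvature $1$ with respect to $n$.

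On a torus it also gives $\int\omega\wedge\omega=0$. By the Riemann bilinear relation, the two periods of $\omega$ have zero cross product. Thus **the periods of $F$, which equal those of $\omega$, are parallel.**

### 4.3. Deforming a minimizer

**Lemma 6.** *Let $X_s$, $0\le s<1$, be a smooth family of immersions of a closed surface, all with the same constant mean curvature $H$. If $X_0$ parametrizes an isoperimetric boundary enclosing volume $V$, then so does every $X_s$.*

*Proof.* The set of such $s$ is closed, by the smooth compactness of isoperimetric regions. Suppose $s$ belongs to it. For $s'$ near $s$, the map $X_{s'}$ is an embedding. These embeddings are all critical for $\text{area}-2H\,\text{volume}$, so that functional has the constant value $I(V)-2HV$ on them.

If $X_{s'}$ does not enclose volume $V$, pass to the nearby parallel surface that does. Since $Q(1)<0$, this strictly decreases the functional. The new surface has area less than $I(V)$, a contradiction. So $X_{s'}$ encloses volume $V$ and has area $I(V)$. The set is therefore also open. $\square$

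*Proof of Theorem 2.* Let $X:\Sigma\to\mathbb S^3_\tau$ conformally parametrize an isoperimetric torus, and let $\omega=\omega[X]$. Choose positively oriented orthonormal coordinates on $\mathbb R^3$ so that the periods of $\omega$ are parallel to the third axis.

**Step 1: Bäcklund transforms.** We use the simple factor dressing of harmonic map theory [U]. Let $\lambda\notin\{\pm i,\mu_0,\bar\mu_0\}$, and let $\ell\subset\Sigma\times\mathbb C^2$ be a $\nabla^\lambda$-parallel line bundle. Write the orthogonal projection onto $\ell$ as $\Pi=\frac12(1-ie)$, where $e:\Sigma\to\mathbb S^2$. Put
$$g_\mu=(1-\Pi)+\frac{\mu-\lambda}{\mu-\bar\lambda}\,\Pi,\qquad \hat\nabla^\mu=g_\mu\circ\nabla^\mu\circ g_\mu^{-1}.$$
The bundle $\ell^\perp$ is $\nabla^{\bar\lambda}$-parallel. So the possible poles at $\lambda$ and $\bar\lambda$, which lie in the off-diagonal blocks of $\hat\nabla^\mu$, cancel. Also $\hat\nabla^\infty=d$. Hence $\hat\nabla^\mu$ is the family associated with a form $\hat\omega$. The residue at $-i$ and the expansion at $\infty$ give
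$$\hat\omega'=g_{-i}\,\omega'\,g_{-i}^{-1},\qquad \hat\omega=\omega-(\operatorname{Im}\lambda)\,de. \tag{15}$$
Thus $\hat\omega$ is admissible and has the same periods as $\omega$.

Define $\hat X=e^{-k\varrho}g_{\mu_0}X$, where the real function $\varrho$ on $\Sigma$ is determined by $|\hat X|=1$. Then $e^{k(t+\varrho)}\hat X$ is $\hat\nabla^{\mu_0}$-parallel. By Lemma 5(b), $\hat X$ is a conformal immersion of the closed torus $\Sigma$ with mean curvature $H$, and $\omega[\hat X]=\hat\omega$. If $\lambda$ is real, then $\hat X=X$.

**Step 2: a path of transforms.** As in [Hi], we use that the holonomies of $\nabla^\mu$ along the two generators of $\pi_1(\Sigma)$ commute. They are holomorphic in $\mu$ and equal the identity at $\infty$.

If both traces are identically $2$, unitarity makes both holonomies trivial for real $\mu$, hence for all $\mu$. Otherwise one holonomy has distinct eigenvalues outside a countable set, and its eigenlines are invariant under the other.

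In either case we can choose a segment $\lambda_s$, $0\le s\le1$, from a real point to $-i$ that avoids $\bar\mu_0$, together with a smooth family of $\nabla^{\lambda_s}$-parallel line bundles for $s<1$. Step 1 gives a smooth family $X_s$, $0\le s<1$, with $X_0=X$. By Lemma 6, every $X_s$ is isoperimetric, with the same volume.

**Step 3: the end of the path.** Along a sequence $s_j\to1$, the surfaces $X_{s_j}(\Sigma)$ converge smoothly to an embedded torus. Their conformal flat metrics of area one converge smoothly too. The maps $X_{s_j}$ are isometries from one fixed flat torus to these metrics. So a subsequence converges smoothly to a conformal embedding $\hat X$.

By (15), the projections $\Pi_{s_j}$ also subconverge smoothly, to some $\Pi$. Parallelism gives
$$(1-\Pi_s)\,\omega'\,\Pi_s=(\lambda_s+i)(1-\Pi_s)\,\partial\Pi_s .$$
In the limit, the image of $\Pi$ is invariant under the nonzero nilpotent matrix $\omega'$. It must therefore be $\ker\omega'$, which is the $i$-eigenspace of $n$. Hence $e=n$ and $\hat\omega=\omega+dn$.

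This is the parallel Euclidean surface at distance $1$. The form $\hat\omega$ is $\omega$ composed with minus the trace-free Euclidean shape operator, which reverses orientation. So $\hat n=-n$.

By (10), the limiting $g_{\mu_0}$ multiplies the $i$-eigenspace of $n$ by
$$\frac{\mu_0+i}{\mu_0-i}=Re^{i\phi},\qquad R=\frac{1+\gamma}{1-\gamma},\qquad e^{i\phi}=\frac{H+i\tau}{H-i\tau},$$
and fixes its orthogonal complement. Note that $|\Pi X|^2=\frac12(1+n\cdot p)$. Thus $\hat p$ is obtained from $p$ by rotating through the angle $\phi$ about $n$ and multiplying $\frac{1+n\cdot p}{1-n\cdot p}$ by $R^2$.

By Lemma 5(c),
$$\frac{1+\nu}{1-\nu}=R\,\frac{1+n\cdot p}{1-n\cdot p}.$$
Applying the same formula to $(\hat n,\hat p)$ gives $\hat\nu=-\nu$. Hence $|\hat v|=|v|$ and $\hat v=e^{\phi\jmath}v$. Since $(\tau+iH)e^{i\phi}=-(\tau-iH)$,
$$\hat Y=-\tau n+\gamma(\tau+H\jmath)\hat v=-Y .$$
So $\hat{\mathbf Y}=-\mathbf Y$.

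**Step 4: conclusion.** The integral $\beta$ of Lemma 4 is cubic in $\mathbf Y$, so $\beta(X_{s_j})\to-\beta(X)$. Hence $\beta(X_s)=0$ for some $s\in[0,1)$. The periods of $F$ are constant along the path, so Lemma 4 gives $\nu\equiv0$ on this $X_s$.

The maps $\mathbf Y_s$ form a smooth family of harmonic maps from a fixed Riemann surface. Their energy $\int q=\delta A+\epsilon\int\nu^2$ is therefore constant. The area is constant as well, so $\nu\equiv0$ on $X$. Thus $X(\Sigma)$ is the Hopf preimage of a closed curve of constant curvature, that is, of a circle. $\square$

## 5. Proof of Theorem B

A solid Hopf torus of volume $V$ has boundary area $I_T(V)=2\sqrt{V(\mathcal V-V)}$. Put
$$Z=I^2-I_T^2\le0.$$
Let $\mathcal S$, $\mathcal T$, $\mathcal G$ be the sets of volumes that admit an isoperimetric boundary of genus $0$, $1$, and at least $2$, respectively. They are closed in $(0,\mathcal V)$ and cover it. Small volumes lie only in $\mathcal S$. By Theorem 2, $Z=0$ on $\mathcal T$.

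The profile is concave and symmetric about $\mathcal V/2$. For an isoperimetric region of volume $V$,
$$I'_+(V)\le2H\le I'_-(V).$$
If $V\le\mathcal V/2$ we may assume $H\ge0$, passing to the complement if necessary when $V=\mathcal V/2$.

### 5.1. An estimate for spheres

Parametrize the spheres by $t=1/(1+H^2)\in(0,1]$. Then $\gamma^2=ct$, and (4) becomes
$$A_H=2\pi t\Big(2-\sum_{j\ge1}\frac{2\gamma^{2j}}{4j^2-1}\Big)\ \ge\ 2\pi t\,(2-\gamma^2). \tag{16}$$
In particular, $A_H$ is strictly concave in $t$, and
$$\delta A_H\ge8\pi(1+\tau^2). \tag{17}$$

**Lemma 7.** *If $A_H\le2\pi$ and $A_H^2\le4V_H(\mathcal V-V_H)$, then*
$$\mathcal V-2V_H>\sqrt{A_H(2\pi-A_H)}.$$

*Proof.* The area is concave in $t$ and exceeds $2\pi$ at $t=1$. So $\{A_H\le2\pi\}$ is an initial interval in $t$, on which the area increases. Write $A_H=2\pi(1-x^2)$ there, with $0\le x<1$.

By (16), $1-x^2\ge t(2-t)$. Hence $t\le1-x$ and $H^2\ge x/(1-x)$. Integrating $dV_H=dA_H/2H$ gives
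$$V_H\le2\pi\int_x^1\sqrt{y(1-y)}\,dy<\pi\int_x^1(1+2y)\sqrt{\frac{1-y}{1+y}}\,dy=\pi(1-x)\sqrt{1-x^2}.$$
Consequently
$$\mathcal V-2V_H\ge\frac{A_H^2}{4V_H}-V_H>2\pi x\sqrt{1-x^2}=\sqrt{A_H(2\pi-A_H)}.\qquad\square$$

### 5.2. Genus at least two does not occur

The Yang–Yau argument [YY] tests stability with a balanced meromorphic function of degree at most $\lfloor(g+3)/2\rfloor$; see also [TU]. It gives
$$\int q\le8\pi\lfloor(g+3)/2\rfloor$$
on any isoperimetric boundary. By (2),
$$\delta A\le8\pi\qquad\text{if }g\ge2. \tag{18}$$

Taking $f=1$ in (3) gives an upper barrier $\tilde Z=a^2-I_T^2$ for $Z$. At the point of contact,
$$\tilde Z'=4\zeta,\quad\text{where }\ \zeta:=HA-(\mathcal V-2V),$$
$$\tilde Z''=-\frac2A\Big(\epsilon\int\nu^2+8\pi(g-1)\Big).$$
In particular, $Z$ is concave on every interval contained in $\mathcal G$.

Suppose that $\mathcal G\ne\emptyset$, and let $v_0=\min\mathcal G\in(0,\mathcal V/2]$. Take an isoperimetric boundary of genus at least two enclosing volume $v_0$, with $H\ge0$. We claim that it has $\zeta<0$.

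- Suppose $v_0\in\mathcal S$. By (18), $A\le2\pi$ and $HA\le\sqrt{A(2\pi-A)}$. Lemma 7, applied to the isoperimetric sphere with the same area and volume, gives $\zeta<0$.
- Suppose $v_0\notin\mathcal S$. Then a left neighbourhood of $v_0$ lies in $\mathcal T$, so $\tilde Z\ge Z=0$ there. Since $\tilde Z(v_0)=0$ and $\tilde Z''(v_0)<0$, we get $\tilde Z'(v_0)<0$.

It follows that $v_0<\mathcal V/2$ and $Z'_+(v_0)<0$. So volumes slightly larger than $v_0$ are not in $\mathcal T$.

By (17) and (18),
$$\begin{aligned}I\,\big((I'_-)^2+4\big)&\ge8\pi(1+\tau^2)&&\text{on }\mathcal S\cap(0,\mathcal V/2],\\ I\,\big((I'_+)^2+4\big)&\le8\pi&&\text{on }\mathcal G\cap(0,\mathcal V/2).\end{aligned} \tag{19}$$
As $I$ is concave, volumes slightly larger than $v_0$ are not in $\mathcal S$ either.

Let $v_1$ be the first point of $\mathcal S\cup\mathcal T\cup\{\mathcal V/2\}$ after $v_0$. Then $Z$ is concave on $[v_0,v_1]$, so $Z(v_1)<0$ and $Z'_-(v_1)<0$. We check the three possibilities for $v_1$.

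- It is not in $\mathcal T$, because $Z(v_1)<0$.
- It is not $\mathcal V/2$, because there $Z'_-=2II'_-\ge0$.
- It is not in $\mathcal S$, by (19) and $I'_-(v_1)=\lim_{v\uparrow v_1}I'_+(v)$.

This contradiction shows that $\mathcal G=\emptyset$.

### 5.3. The transition

As $t$ runs over $(0,1]$, the area $A_H$ first increases and then possibly decreases. The same holds for $V_H$, which ends at $\mathcal V/2$. So every $V\in(0,\mathcal V/2]$ is attained exactly once on the increasing branch. Let $I_S(V)$ be the corresponding area, and put
$$Z_S=I_S^2-I_T^2.$$
The only sphere with $V_H\le\mathcal V/2$ that may lie off this branch is $S_0$.

We have $Z_S'=4\zeta$, where now $\zeta=HA_H-(\mathcal V-2V_H)$. Along the family of spheres,
$$d\zeta=\frac{d\big((1+H^2)A_H^2\big)}{2HA_H},\qquad \sqrt{1+H^2}\,A_H=\frac{2\pi}{\sqrt c}\big(\gamma+(1-\gamma^2)\operatorname{artanh}\gamma\big).$$
The last bracket has derivative $2-2\gamma\operatorname{artanh}\gamma$, which changes sign once, from positive to negative. Also $\zeta\to-\mathcal V$ as $t\to0$, and $\zeta=0$ at $t=1$. So $\zeta$ is first negative and then possibly positive.

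Hence **$Z_S$ has at most one zero $V_*$ in $(0,\mathcal V/2]$. It is negative before that zero and positive after it.** If there is no zero, it is negative throughout.

Next, consider how area depends on $\tau$. For a fixed surface in $\mathbb S^3$, with round area element $dA_1$ and round angle function $\nu_1$,
$$\frac{\operatorname{Area}_\tau}{\tau}=\int\sqrt{1+(\tau^{-2}-1)\nu_1^2}\;dA_1. \tag{20}$$
For a topological sphere $\nu_1\not\equiv0$, so this is strictly decreasing in $\tau$. The enclosed fraction of the volume does not depend on $\tau$.

For the great sphere, (20) decreases from $\infty$ to $4\pi<2\pi^2$ as $\tau$ runs over $(0,1)$. By (4), $\tau_*$ is therefore well defined, and $A_0-I_T(\mathcal V/2)$ has the sign of $\tau_*-\tau$. In particular, $S_0$ is not isoperimetric if $\tau<\tau_*$.

If $\tau\ge\tau_*$, we claim that the increasing branch is the whole family. Indeed,
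$$\frac{cA_H}{2\pi}=\gamma^2+\gamma(1-\gamma^2)\operatorname{artanh}\gamma$$
is concave in $\gamma^2$, and $\gamma\le\gamma_*:=\sqrt{1-\tau_*^2}$. By the equation defining $\tau_*$, its $\gamma$-derivative at $\gamma_*$ is
$$3\gamma_*+(1-3\gamma_*^2)\operatorname{artanh}\gamma_*=\frac{\gamma_*}{\tau_*^2}\,\big(3\pi\tau_*^3-2\pi\tau_*+2\big).$$
This is positive, because the minimum of the cubic on $(0,\infty)$ is $2-4\sqrt2\,\pi/9>0$. The claim follows.

Thus, for every $\tau$, an isoperimetric ball of volume $V\le\mathcal V/2$ is the one on the increasing branch, and has area $I_S(V)$. We can now identify the minimizers.

- On the interval where $Z_S<0$, the closed sets $\mathcal S$ and $\mathcal T$ are disjoint and cover it. Small volumes lie in $\mathcal S$, so by connectedness only balls occur.
- Where $Z_S>0$, only solid Hopf tori occur.
- At a zero of $Z_S$ both occur, because $\mathcal S$ is closed and the two areas agree.

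It remains to locate the zero. If $\tau>\tau_*$, then $Z_S(\mathcal V/2)<0$, so there is none. If $\tau=\tau_*$, then $V_*=\mathcal V/2$, and the minimal area at half volume is $2\pi^2\tau_*$.

Finally, let $\tau<\tau_*$ and suppose that $Z_S(\mathcal V/2)\le0$. Then some embedded sphere bisects the volume and has area at most $2\pi^2\tau$. By (20), the same sphere has area less than $2\pi^2\tau_*$ in $\mathbb S^3_{\tau_*}$. This contradicts the case $\tau=\tau_*$. Hence $V_*$ exists and is less than $\mathcal V/2$. Theorem B is proved. $\square$

*Proof of Corollary C.* Every sweepout has a slice that bisects the volume, so the width is at least $I(\mathcal V/2)$. By Theorems A and B, and the classical case $\tau=1$, this number is the stated area.

For the opposite inequality, use the sweepout by Hopf tori if $\tau\le\tau_*$. If $\tau\ge\tau_*$, use the balls $\Omega_H$, followed by the complements of their antipodal images. In each case the largest slice is the one at half volume. $\square$
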